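\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\def\p{\partial}
\def\e{\epsilon}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\fk{{\mathfrak k}}
\def\uR{\underline{R}}
\def\Ric{\mathrm{Ric}}
\def\Re{\mathrm{Re}\,}

\begin{document}

\title[The Calabi flow without curvature bounds]{Convergence of the Calabi flow without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\omega)$ be a compact extremal K\"ahler manifold of dimension $n$. We consider any long time solution of the Calabi flow in $[\omega]$, smooth or weak, modified by the extremal vector field. When $n\le 2$, it is smooth for large time and converges exponentially to an extremal metric. When $n\geq 3$, the same holds if and only if the potential satisfies a growth condition of order zero. The bound $\phi(t)\geq -C(1+t)^{n/(n-2)}$ is enough, and so is a one-sided bound on the scalar curvature. For weak solutions the condition cannot be removed in any dimension $n\ge 3$.
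\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, with $V=\int_M\omega^n$. We write
\[
\cH=\{\phi\in C^\infty(M):\omega_\phi=\omega+\ddb\phi>0\},\qquad \mu_\phi=V^{-1}\omega_\phi^n .
\]
Let $R_\phi$ be the scalar curvature of $\omega_\phi$ and $\uR$ its mean. To find constant scalar curvature (cscK) metrics, and more generally extremal metrics, Calabi \cite{Calabi} proposed the flow
\[
\frac{\p\phi}{\p t}=R_\phi-\uR .
\]
X.X. Chen conjectured that it never becomes singular in finite time; a counterexample on $\mathbb{CP}^{10}$ is given in the recent preprint \cite{OpenAI}. The flow can nevertheless always be continued in a weak sense. By work of Streets \cite{Streets1, Streets2} and Berman--Darvas--Lu \cite{BDL}, a \emph{weak Calabi flow} exists for all time from every point of the completion $\cE^2$ of $\cH$, and it agrees with the smooth flow while the latter exists. This paper is about the behavior at infinite time. For an individual solution, the first two cases of Donaldson's picture \cite{Donaldson04} lead to the following statement.

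\begin{conj}\label{C-1}
If $[\omega]$ contains an extremal metric, then every smooth long time solution of the Calabi flow converges smoothly to an extremal metric, after pulling back by a one-parameter group of automorphisms.
\end{conj}

He \cite{He} proved this for cscK classes without holomorphic vector fields, assuming that the flow from \emph{every} initial metric has bounded Ricci curvature; see also Sz\'ekelyhidi \cite{Sz}. Li--Wang--Zheng \cite{LWZ} treated initial metrics joined to an extremal metric by a path of initial metrics with long time solutions, assuming also a uniform scalar curvature bound for this family when $n\geq 3$. On cscK surfaces, Li--Wang \cite{LW} provide such paths when the Calabi energy is small. In higher dimensions, the strongest result we know is due to Li--Zhang--Zheng \cite[Theorem 1.3]{LZZ} and rests on the estimates of Chen--Cheng \cite{ChenCheng}. It gives convergence if the scalar curvature is uniformly bounded in $L^p$ for some $p>n$ and the initial metric is invariant under the imaginary part of the extremal vector field. With no curvature assumption, \cite{BDL} shows that the weak flow in a cscK class converges in the $L^1$ Mabuchi distance $d_1$. This gives no control of the metrics themselves.

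We shall obtain smooth convergence with no assumption on curvature or symmetry. Suppose $\omega$ is extremal. Let $\theta=R_0-\uR$, and let $\sigma_t$ be the flow of $\Re\nabla^{1,0}\theta$. Given a weak Calabi flow $\phi(t)$, the \emph{modified flow} is
\begin{equation}\label{E-mod}
u(t)=\phi(t)\circ\sigma_{-t}-\int_0^t\theta\circ\sigma_{-s}\,ds ,
\end{equation}
so that $\omega_{u(t)}=\sigma_{-t}^*\omega_{\phi(t)}$. If $\omega$ is cscK, then $u=\phi$. We say that the flow \emph{converges smoothly} if there are $T,\lambda>0$ and an extremal potential $u_\infty\in\cH$ such that $\phi(t)$ is a smooth solution in $\cH$ for $t\geq T$, and
\[
\|u(t)-u_\infty\|_{C^m}\leq C_me^{-\lambda t}\qquad\text{for all } m \text{ and all } t\geq T .
\]
We write $u_-=\max(-u,0)$. Our main result is the following.

\begin{thm}\label{T-1}
Let $\omega$ be extremal, and let $\phi(t)$ be the weak Calabi flow with any initial potential in $\cE^2$.
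\begin{enumerate}
\item In every dimension, $u(t)$ converges in $d_1$ to an extremal potential.
\item If $n\leq 2$, the flow converges smoothly.
\item Let $n\geq 3$, $p\in(n,\infty]$ and $\kappa=\frac{1-2/n}{1-2/p}\in(0,1)$. The flow converges smoothly if and only if
\begin{equation}\label{E-hyp}
\int_0^\infty\Big(1+\|u(t)_-\|_{L^p(\mu_{u(t)})}\Big)^{-\kappa}dt=\infty .
\end{equation}
\end{enumerate}
\end{thm}

Condition \eqref{E-hyp} allows the potential to grow faster than linearly. It also holds if the potential is bounded on any set of times of infinite measure.

\begin{cor}\label{C-main}
Let $\omega$ be extremal and $n\geq3$. A smooth long time solution $\phi(t)$ of the Calabi flow converges smoothly under any one of the following conditions:
\begin{enumerate}
\item[(a)] $\phi(t)\geq -C(1+t)^{\frac{n}{n-2}}$;
\item[(b)] $R_{\phi(t)}\geq -C(1+t)^{\frac{2}{n-2}}$;
\item[(c)] $\|R_{\phi(t)}\|_{L^p(\mu_{\phi(t)})}\leq C(1+t)^{\frac{2(p-n)}{p(n-2)}}$ for some $p\in(n,\infty)$;
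\item[(d)] $R_{\phi(t)}\leq C$.
\end{enumerate}
\end{cor}

Together with Theorem \ref{T-1}(2), this contains the convergence statements of \cite{He, LWZ, LZZ} quoted above. The restriction on the dimension in Theorem \ref{T-1}(2) is sharp.

\begin{thm}\label{T-2}
For every $n\geq 3$, there is an initial potential in $\cE^2(\mathbb{CP}^n,\omega_{FS})$ whose weak Calabi flow $\phi(t)$ is an unbounded function for every $t\geq0$.
\end{thm}

\begin{rmk}
We do not prove Conjecture \ref{C-1} in full when $n\geq 3$. Theorem \ref{T-1} reduces it to \eqref{E-hyp}, and we do not know whether \eqref{E-hyp} holds for all smooth initial data. The initial potential in Theorem \ref{T-2} is unbounded, so it is not a counterexample to the conjecture.
\end{rmk}

Like \cite{Streets2, He}, we start from the evolution variational inequality. We keep its remainder term, which controls the entropy. If a weak solution is $\e$-close to a smooth one, this lets us find a slightly later time at which it is $\e/2$-close to another smooth solution, and regularity follows by iteration. The scheme is in the spirit of improvement of flatness arguments such as \cite{Savin}, but it is global and is carried out in the Mabuchi distance.

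\section{The evolution inequality with a remainder term}

We first recall the facts about $\cE^2$ that we need. Let $d=d_2$ be the distance on $\cH$ given by the norms $\|\cdot\|_{L^2(\mu_\phi)}$, and $d_p$ its $L^p$ analogue. By Darvas \cite{Darvas15, Darvas17}, the completion of $(\cH,d)$ is the finite energy class $\cE^2$ of $\omega$-plurisubharmonic functions. It is a CAT(0) space. For $1\le p<\infty$ and $u,v\in\cE^p$,
\begin{equation}\label{E-darvas}
C^{-1}d_p(u,v)^p\leq\int_M|u-v|^p(d\mu_u+d\mu_v)\leq C\,d_p(u,v)^p .
\end{equation}
The Monge--Amp\`ere energy $E$, with $E(0)=0$ and differential $\mu_\phi$, is continuous, concave along line segments and affine along geodesics.

Let $\psi\in\cH$ and $u\in\cE^2$, and choose $u_j\in\cH$ decreasing to $u$. Then $d(u_j,u)\to0$, and Chen's geodesics \cite{Chen00} from $\psi$ to $u_j$ decrease to the geodesic $\gamma_s$, $0\leq s\leq1$, from $\psi$ to $u$. The function $\gamma_{\zeta+\bar\zeta}(z)$ is $\omega$-plurisubharmonic in $(\zeta,z)$. We denote its initial velocity by
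\[
\ell_\psi(u)=\lim_{s\downarrow0}\frac{\gamma_s-\psi}{s}=\inf_{s>0}\frac{\gamma_s-\psi}{s}.
\]
Exchanging two infima shows that $\ell_\psi(u_j)$ decreases to $\ell_\psi(u)$. The following relations, known for smooth endpoints \cite{Chen00, Darvas15}, therefore pass to the limit:
\begin{gather}
s\,\ell_\psi(u)\leq\gamma_s-\psi\leq s(u-\psi),\label{E-l1}\\
\int_M\ell_\psi(u)\,d\mu_\psi=E(u)-E(\psi),\qquad \|\ell_\psi(u)\|_{L^p(\mu_\psi)}=d_p(\psi,u)\quad(p=1,2).\label{E-l2}
\end{gather}
Along a smooth curve $\psi(t)$ in $\cH$ we have
\begin{equation}\label{E-var}
\frac12\frac{d}{dt}d^2(\psi(t),u)=-\int_M\frac{\p\psi}{\p t}\,\ell_{\psi(t)}(u)\,d\mu_{\psi(t)} .
\end{equation}
For $u\in\cH$ this is Chen's formula \cite{Chen00}. It extends to $\cE^2$ because $\|\ell_\psi(u_j)-\ell_\psi(u)\|_{L^1(\mu_\psi)}=E(u_j)-E(u)$ tends to zero uniformly in $\psi$.

The $K$-energy $K$ has differential $(\uR-R_\phi)\mu_\phi$. By \cite{BB, BDL}, its greatest lower semicontinuous extension to $\cE^2$ is geodesically convex and is given by the Chen--Tian formula \eqref{E-CT} below. The weak Calabi flow is the gradient flow of this extension \cite[Section 6]{BDL}. It is a continuous semigroup, it does not increase $d$ (as Calabi--Chen \cite{CalabiChen} proved in the smooth case), and $K(\phi(t))$ is finite for $t>0$. For $v\in\cE^2$, $t\geq 0$ and $s>0$, it satisfies
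\begin{equation}\label{EVI}
d^2(v,\phi(t+s))-d^2(v,\phi(t))\leq 2s\big(K(v)-K(\phi(t+s))\big).
\end{equation}

For $\psi\in\cH$ and $u\in\cE^2$, the amount by which $K$ exceeds its linearization at $\psi$ is
\[
B_\psi(u)=K(u)-K(\psi)+\int_M(R_\psi-\uR)\,\ell_\psi(u)\,d\mu_\psi .
\]

\begin{prop}\label{P-evi}
Let $\phi(t)$ be a weak Calabi flow and $\psi(t)$ a smooth one. For $t>0$, the upper right derivative of the squared distance satisfies
\begin{equation}\label{E-evi}
\frac12\frac{d^+}{dt}d^2(\psi(t),\phi(t))\leq-B_{\psi(t)}(\phi(t)).
\end{equation}
\end{prop}

\begin{proof}
Use \eqref{EVI} with $v=\psi(t+s)$, and then \eqref{E-var} with $u=\phi(t)$. The increment of $\frac12d^2(\psi,\phi)$ over $[t,t+s]$ is at most
\[
s\big(K(\psi(t+s))-K(\phi(t+s))\big)-s\int_M(R_{\psi(t)}-\uR)\,\ell_{\psi(t)}(\phi(t))\,d\mu_{\psi(t)}+o(s).
\]
Divide by $s$ and use the lower semicontinuity of $K$.
\end{proof}

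Next we compare $B=B_\psi(u)$ with the entropy. Put $w=u-\psi$ and $\rho=w-\ell_\psi(u)\geq0$. For a smooth closed real $(1,1)$-form $\chi$, set
\begin{gather*}
I=\int_Mw\,(d\mu_\psi-d\mu_u),\qquad J=\int_Mw\,d\mu_\psi-E(u)+E(\psi)=\int_M\rho\,d\mu_\psi,\\
E_\chi=\frac1V\sum_{i=0}^{n-1}\int_Mw\,\chi\wedge\omega_u^i\wedge\omega_\psi^{n-1-i},\qquad
J_\chi=\int_Mw\,\mathrm{tr}_{\omega_\psi}\chi\,d\mu_\psi-E_\chi .
\end{gather*}
These functionals of $u$ are continuous on $\cE^2$ \cite{Darvas15, BDL}. Integration by parts for smooth $u$, followed by approximation, gives
\begin{equation}\label{E-IJ}
0\leq J\leq I,\qquad \int_M|\p w|_{\omega_\psi}^2d\mu_\psi\leq nI,\qquad J_{\omega_\psi}=(n+1)J-I .
\end{equation}
It also shows that $J_\chi$ is nonnegative and convex along line segments when $\chi\geq0$. Since $J_\chi$ is linear in $\chi$, it follows that
\begin{equation}\label{E-Jchi}
|J_\chi|\leq n\Lambda I\qquad\text{if }-\Lambda\omega_\psi\leq\chi\leq\Lambda\omega_\psi .
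\end{equation}

If $\mu_u=f\mu_\psi$, let $H=\int_Mf\log f\,d\mu_\psi$ and $q=(\sqrt f-1)^2$. If there is no density, let $H=\infty$. For $H<\infty$ and measurable $g\geq0$, we have
\begin{equation}\label{E-ent}
\int_Mq\,d\mu_\psi\leq H,\qquad f\leq2+2q,\qquad \int_Mg\,d\mu_u\leq H+\int_M(e^g-1)\,d\mu_\psi .
\end{equation}
The first and last inequalities follow from $q\leq f\log f-f+1$ and $gf\leq f\log f-f+e^g$. The last one also holds for bounded $g$ of either sign.

\begin{prop}\label{P-B}
We have
\begin{equation}\label{E-B}
B=H+J_{\Ric(\omega_\psi)}-\int_MR_\psi\,\rho\,d\mu_\psi .
\end{equation}
If $B$ is finite, then
\begin{equation}\label{E-BH}
H\leq B+CI,\qquad I\leq C\,d(\psi,u)H^{1/2},\qquad H\leq2B+C\,d^2(\psi,u),
\end{equation}
where $C$ depends only on $n$ and a bound for the Ricci curvature of $\omega_\psi$.
\end{prop}

\begin{proof}
The Chen--Tian formula reads
\begin{equation}\label{E-CT}
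K(u)-K(\psi)=H+\uR\,(E(u)-E(\psi))-E_{\Ric(\omega_\psi)} .
\end{equation}
Together with \eqref{E-l2} it gives \eqref{E-B}. The first inequality in \eqref{E-BH} then follows from \eqref{E-IJ} and \eqref{E-Jchi}. For the second, write $I=\int_Mw(1+\sqrt f)(1-\sqrt f)\,d\mu_\psi$ and use the Cauchy--Schwarz inequality, \eqref{E-darvas} and \eqref{E-ent}. The first two inequalities imply the third.
\end{proof}

Finally we describe the stationary points that will serve as limits. Let $\fk$ be the finite dimensional space of real functions $h$ for which $\nabla^{1,0}h$ is holomorphic; it contains the constants. Let $\sigma^h_t$ be the flow of $X_h=\Re\nabla^{1,0}h$, and put
\[
T^h_t\phi=\phi\circ\sigma^h_t+\int_0^th\circ\sigma^h_s\,ds,\qquad\text{so that }\ \omega_{T^h_t\phi}=(\sigma_t^h)^*\omega_\phi .
\]
These maps generate a group $\Gamma$ of isometries for all the $d_p$. They change $K$ by constants, so they preserve $B$ and commute with the weak flow. The curve $t\mapsto T^h_t0$ is the smooth geodesic with initial velocity $h$.

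Let $\cO=\Gamma\cdot0$. The Killing fields $\mathrm{Im}\,\nabla^{1,0}h$ generate a compact group of holomorphic isometries of $\omega$. The Cartan decomposition of its complexification gives
\begin{equation}\label{E-orbit}
\cO=\{T^h_10:h\in\fk\},\qquad d(0,T^h_10)=\|h\|_{L^2(\mu_0)} .
\end{equation}
So closed $d$-balls in $\cO$ are compact in $C^\infty$, and $\cO$ is closed. As $\Gamma$ is transitive on $\cO$, \eqref{E-orbit} also shows that $\cO$ is geodesically convex. Hence there is a $1$-Lipschitz nearest point projection $\pi:\cE^2\to\cO$. By \eqref{E-var},
\begin{equation}\label{E-perp}
\pi(u)=0\quad\Longrightarrow\quad \ell_0(u)\perp\fk\ \text{ in }L^2(\mu_0).
\end{equation}

When $\omega$ is extremal, $\theta\in\fk$ and \eqref{E-mod} says that $u(t)=T^\theta_{-t}\phi(t)$. Isometries preserve $\theta$, so $X_\theta$ commutes with Killing fields. Being real holomorphic, it then commutes with every $X_h$. Also $X_\theta h=X_h\theta$. Thus $T^\theta_t$ is central in $\Gamma$. It follows that the modified flow is a semigroup which does not increase $d$, commutes with $\Gamma$ and satisfies \eqref{E-evi}. It fixes $0$, since $T^\theta_t0$ solves the Calabi flow, and hence it fixes every point of $\cO$. Its smooth solutions satisfy
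\begin{equation}\label{E-modpde}
\frac{\p u}{\p t}=R_u-\uR-\theta-X_\theta u .
\end{equation}

\section{Strict convexity of the $K$-energy}

In this section we bound $B$ from below in the directions normal to $\cO$. We first need to control the set where a potential is very negative. The argument for \eqref{E-vol} is a standard one in pluripotential theory, going back to Ko\l odziej (see \cite{GZ}). Inequality \eqref{E-tail} is a variant, for small potentials, of the Moser--Trudinger estimates of Di Nezza--Guedj--Lu \cite{DGL}.

\begin{prop}\label{P-tail}
Let $\psi\in\cH$ satisfy $\omega/2\leq\omega_\psi\leq2\omega$, and let $u\in\cE^2$, $w=u-\psi$ and $\delta>0$. Suppose $m=\mu_u(w<-\delta)<1$. Then
\begin{equation}\label{E-vol}
\mu_\psi(w<-\delta-r)\leq C\exp(-\alpha\,r\,m^{-1/n})\qquad\text{for all }r>0.
\end{equation}
If $H$ and $N=\|w_-\|_{L^n(\mu_u)}$ are finite, then
\begin{equation}\label{E-tail}
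\int_{\{w<-2\delta\}}w^2d\mu_u\leq CN\Big(H+\exp\big(-\tfrac{\alpha}{2}\,\delta\,m^{-1/n}\big)\Big).
\end{equation}
The constants $\alpha,C>0$ depend only on $(M,\omega)$.
\end{prop}

\begin{proof}
Let $F\subset\{w<-\delta-r\}$ be a compact set of positive volume. Let $U$ be the upper semicontinuous regularization of the supremum of all $\omega_\psi$-plurisubharmonic functions that are nonpositive on $F$. Then $U$ is bounded and nonnegative, it vanishes almost everywhere on $F$, and $\mu_{\psi+U}(F)=1$ \cite{GZ}. Put $L=\sup U$, $\tau=\min(1,r/L)$ and $v=\tau(U-L)-\delta$. Since $-\delta-r\leq v\leq-\delta$, the comparison principle for finite energy potentials \cite{GZ} gives
\[
\tau^n\leq\mu_{\psi+v}(F)\leq\mu_{\psi+v}(w<v)\leq\mu_u(w<v)\leq m<1 .
\]
Hence $L\geq r\,m^{-1/n}$. The function $U-L$ is $2\omega$-plurisubharmonic with supremum zero. By the uniform exponential integrability of such functions,
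\[
\mu_\psi(F)e^{\alpha L}\leq\int_Me^{-\alpha(U-L)}d\mu_\psi\leq C .
\]
This proves \eqref{E-vol}.

For \eqref{E-tail} we may assume $N>0$. If $s\geq\delta$, then $\mu_u(w<-s)\leq\min(m,(N/s)^n)$. Applying \eqref{E-vol} with $s$ in place of both $\delta$ and $r$, we get
\[
\mu_\psi(w<-2s)\leq CZ\exp\Big(-\frac{\alpha s^2}{2N}\Big),\qquad Z=\exp\big(-\tfrac\alpha2\,\delta\,m^{-1/n}\big).
\]
Let $g=\alpha w^2/(16N)$ on $\{w<-2\delta\}$ and $g=0$ elsewhere. Then $\mu_\psi(g>y)\leq CZe^{-2y}$ for all $y\geq0$, so $\int_M(e^g-1)d\mu_\psi\leq CZ$. Now use \eqref{E-ent}.
\end{proof}

For the rest of this section the base point is $\psi=0$, and integrals are taken with respect to $\mu_0$ unless another measure is shown. On smooth potentials, the Hessian of $K$ is $\int|\bar\p\nabla^{1,0}v|^2$, whose kernel is $\fk$. The next result extends this positivity to finite energy potentials.

\begin{prop}\label{P-conv}
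For each $D_0$ there is a constant $C$ such that
\[
I(u)+H(u)\leq C\,B_0(u)
\]
for all $u\in\cE^2$ with $\ell_0(u)\perp\fk$ and $d(0,u)\leq D_0$.
\end{prop}

\begin{proof}
We claim that there is $c>0$ such that
\begin{equation}\label{E-loc}
\ell_0(u)\perp\fk,\quad J(u)\leq c\quad\Longrightarrow\quad B_0(u)\geq cJ(u).
\end{equation}
The claim suffices. Indeed, if $J(u)>c$, choose a point $\gamma_s$ on the geodesic from $0$ to $u$ with $J(\gamma_s)=c$. Since $\ell_0(\gamma_s)=s\ell_0(u)$ and $K$ is convex, $c^2\leq B_0(\gamma_s)\leq sB_0(u)$. On the other hand $J(u)\leq CD_0$ by \eqref{E-darvas}. So $J\leq CB_0$ in all cases, and we conclude from $I\leq(n+1)J$ and \eqref{E-BH}.

Suppose \eqref{E-loc} fails for every $c$. Then there are $u_j$ with $\ell_0(u_j)\perp\fk$ and
\[
J(u_j)=\e_j^2\to0,\qquad \e_j>0,\qquad B_0(u_j)\leq\e_j^2/j .
\]
Here $\e_j\neq0$ because $J=E=0$ forces $u=0$. We use the subscript $j$ for the quantities attached to $u_j$, and $\eta$ will denote an arbitrary smooth function. We have $I_j+H_j\leq C\e_j^2$. Also $E(u_j)=0$ by \eqref{E-l2}, so $\int u_j=\e_j^2$.

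\medskip
\emph{Step 1: the limit.} By \eqref{E-IJ} and \eqref{E-ent}, we can pass to a subsequence so that $v_j=u_j/\e_j\to v$ weakly in $W^{1,2}$ and strongly in $L^2$, and $g_j=2(\sqrt{f_j}-1)/\e_j\to g$ weakly in $L^2$. Since $\|\rho_j\|_{L^1}=\e_j^2$, we have $\ell_0(u_j)/\e_j\to v$ in $L^1$. Hence $v\perp\fk$.

Note that $f_j-1=\e_jg_j+q_j$. Taking $\chi=\ddb\eta$ and using \eqref{E-Jchi}, we find
\[
\int\eta(f_j-1)=E_\chi(u_j)=\int u_j\Delta\eta+O(\e_j^2),
\]
where $\Delta=\mathrm{tr}_\omega\ddb$. Therefore $g=\Delta v$ and $v\in W^{2,2}$. Put $A=\int|\p v|^2$. The last inequality of \eqref{E-ent}, applied to $\e_j\eta$, gives $\liminf\e_j^{-2}H_j\geq\int(\eta\Delta v-\eta^2/2)$. Thus
\begin{equation}\label{E-s1}
\liminf\e_j^{-2}H_j\geq\frac12\int(\Delta v)^2 .
\end{equation}

\emph{Step 2: the functional $I$.} We show that
\begin{equation}\label{E-s2}
1+A/2\leq\liminf\e_j^{-2}I_j\leq\limsup\e_j^{-2}I_j\leq A .
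\end{equation}
By the concavity of $E$,
\[
I_j-\e_j^2=E(u_j)-\int u_j\,d\mu_{u_j}\geq E(\e_j\eta)-\e_j\int\eta\,d\mu_{u_j}.
\]
The right side equals $\e_j^2\int(-\frac12|\p\eta|^2-\eta\Delta v)+o(\e_j^2)$. Letting $\eta\to v$ in $W^{1,2}$ gives the lower bound.

For the upper bound, we have $I_j\leq-\e_j^2\int v_jg_j+\int(u_j)_-q_j$ and $-\int v_jg_j\to A$. So it is enough to show that $\int(u_j)_-q_j=o(\e_j^2)$. Fix $\delta>0$ and $\lambda\geq 1$, and let $\Omega_j=\{u_j<-2\delta\}$. By \eqref{E-ent},
\[
\mu_{u_j}(u_j<-\delta)\leq2\delta^{-2}\int u_j^2+2H_j\leq C_\delta\,\e_j^2 .
\]
By \eqref{E-vol}, $\mu_0(u_j<-\delta-r)\leq C\exp(-c_\delta r\e_j^{-2/n})$, and so $\int_{\Omega_j}e^{\lambda|u_j|}=o(\e_j^2)$. Then \eqref{E-ent} gives $\lambda\int_{\Omega_j}|u_j|f_j\leq H_j+o(\e_j^2)$. Since $q_j\leq1+f_j$,
\[
\int(u_j)_-q_j\leq2\delta H_j+\int_{\Omega_j}|u_j|(1+f_j)\leq(2\delta+\lambda^{-1})H_j+o(\e_j^2).
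\]
As $\delta$ and $\lambda$ are arbitrary, \eqref{E-s2} follows.

\medskip
\emph{Step 3: the functions $\rho_j$.} We show that for smooth $\xi\geq0$,
\begin{equation}\label{E-s3}
\liminf\e_j^{-2}\int\xi\rho_j\geq\frac12\int\xi|\p v|^2 .
\end{equation}
Let $\gamma_s$ be the geodesic from $0$ to $u_j$, with $s=\zeta+\bar\zeta$, and let $Y=\nabla^{1,0}\eta$. Evaluate the positive current $\omega+\ddb\gamma$ on the vector field $\p_\zeta-\e_jY$. In the sense of distributions,
\[
\p_s^2\gamma-2\e_j\Re Y(\p_s\gamma)+\e_j^2\big(|\p\eta|^2+\gamma_{a\bar b}Y^a\overline{Y^b}\big)\geq0 .
\]
Integrating against $\xi\,d\mu_0$ gives $F_0''-2\e_jF_1'+\e_j^2F_2\geq0$ on $(0,1)$, where
\[
F_0(s)=\int\xi\gamma_s,\qquad F_1(s)=\int\xi_1\gamma_s,\qquad F_2(s)=\int\xi|\p\eta|^2+\int\xi_2\gamma_s .
\]
The smooth functions $\xi_1,\xi_2$ come from integration by parts on $M$ and depend only on $\xi$ and $\eta$. The $F_i$ are continuous on $[0,1]$, with $F_0(0)=F_1(0)=0$ and $F_0'(0+)=\int\xi\,\ell_0(u_j)$. The function
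\[
F_0(s)-2\e_j\int_0^sF_1(r)\,dr+\e_j^2\int_0^s(s-r)F_2(r)\,dr
\]
is convex and vanishes at $0$, so its value at $1$ is at least its right derivative at $0$. That is,
\[
\int\xi\rho_j\geq2\e_j\int_0^1F_1(s)\,ds-\e_j^2\int_0^1(1-s)F_2(s)\,ds .
\]
By \eqref{E-l1}, $\|\gamma_s-su_j\|_{L^1}\leq\e_j^2$. So $\gamma_s/\e_j\to sv$ in $L^1$, uniformly in $s$, and we obtain
\[
\liminf\e_j^{-2}\int\xi\rho_j\geq\int\xi\Big(\Re\langle\p\eta,\p v\rangle-\frac12|\p\eta|^2\Big).
\]
Letting $\eta\to v$ proves \eqref{E-s3}.

Taking $\xi=1$ gives $A\leq2$. With \eqref{E-s2}, we conclude that
\begin{equation}\label{E-A}
A=2,\qquad \e_j^{-2}I_j\to2 .
\end{equation}
In particular $\e_j^{-2}\int\rho_j=\frac12\int|\p v|^2$. Applying \eqref{E-s3} to $\xi=\max R_0-R_0$ now yields
\begin{equation}\label{E-s3b}
\limsup\e_j^{-2}\int R_0\,\rho_j\leq\frac12\int R_0|\p v|^2 .
\end{equation}

\emph{Step 4: the functional $J_\chi$.} Let $Q_\chi$ be the symmetric bilinear form with
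\[
Q_\chi(\eta,\eta)=\int\Big(\mathrm{tr}_\omega\chi\,|\p\eta|^2-\langle\chi,\sqrt{-1}\p\eta\wedge\bar\p\eta\rangle\Big).
\]
Then $J_\chi(\e\eta)=\frac12\e^2Q_\chi(\eta,\eta)+O(\e^3)$. If $\chi\geq0$, convexity along line segments gives
\[
J_\chi(u_j)\geq J_\chi(\e_j\eta)+\frac nV\int_M(u_j-\e_j\eta)\,\chi\wedge(\omega^{n-1}-\omega_{\e_j\eta}^{n-1}).
\]
Hence $\liminf\e_j^{-2}J_\chi(u_j)\geq\frac12Q_\chi(\eta,\eta)+Q_\chi(\eta,v-\eta)$, and the right side tends to $\frac12Q_\chi(v,v)$ as $\eta\to v$. For $\chi=\omega$, \eqref{E-IJ} and \eqref{E-A} give the exact limit $\e_j^{-2}J_\omega(u_j)\to n-1=\frac12Q_\omega(v,v)$. Taking $\chi=\Ric(\omega)+C\omega\geq0$ and subtracting, we get
\begin{equation}\label{E-s4}
\liminf\e_j^{-2}J_{\Ric(\omega)}(u_j)\geq\frac12Q_{\Ric(\omega)}(v,v).
\end{equation}

Insert \eqref{E-s1}, \eqref{E-s3b} and \eqref{E-s4} into \eqref{E-B}. By the Bochner formula,
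\[
0\geq\frac12\int\Big((\Delta v)^2-\langle\Ric(\omega),\sqrt{-1}\p v\wedge\bar\p v\rangle\Big)=\frac12\int|\bar\p\nabla^{1,0}v|^2 .
\]
So $v\in\fk$. Since $v\perp\fk$, we get $v=0$, which contradicts $A=2$.
\end{proof}

\begin{cor}\label{C-poinc}
Let $u\in\cE^2$ satisfy $d(u,\cO)\leq D_0$. Put $B=B_{\pi(u)}(u)$ and $N=\|(u-\pi(u))_-\|_{L^n(\mu_u)}$. Then $d_1^2(u,\pi(u))\leq CB$. If $N$ is finite, then also
\[
d^2(u,\cO)\leq C(1+N)B .
\]
The constant $C$ depends only on $(M,\omega)$ and $D_0$.
\end{cor}

\begin{proof}
Using $\Gamma$, we may assume $\pi(u)=0$. By \eqref{E-perp} and Proposition \ref{P-conv}, $I+H\leq CB$. Since $d_1\leq d\leq D_0$, we may also assume that $B$ is small. As $\int u=J$, the Poincar\'e inequality gives $\int u^2\leq CB$, and then $\sup u\leq C$. By \eqref{E-l2}, $d_1(0,u)\leq\int|u|+J\leq CB^{1/2}$.

From $f\leq2+2q$ we get
\[
\mu_u(u<-1)\leq CB<1,\qquad\int_{\{u\geq-2\}}u^2d\mu_u\leq CB .
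\]
Inequality \eqref{E-tail} with $\delta=1$ gives $\int_{\{u<-2\}}u^2d\mu_u\leq CNB$. Now use \eqref{E-darvas}.
\end{proof}

\section{Regularity and convergence of the flow}

In this section $\omega$ is extremal. Write $\|\psi\|_m=\|(1-\Delta)^{m/2}\psi\|_{L^2(\mu_0)}$, and fix $k=n+6$, so that $\|\cdot\|_k$ controls the $C^5$ norm. We begin with a stability statement for smooth solutions; compare \cite{ChenHe, HZ}. We need a form in which the bound on the norm does not deteriorate, since the flow will be restarted infinitely many times.

\begin{prop}\label{P-stab}
There are $r_0,c_0>0$ with the following properties. If $\|\psi\|_k\leq2r_0$, then $\omega/2\leq\omega_\psi\leq2\omega$. If $\psi$ is smooth, $0<r\leq r_0$, and
\[
\|\psi\|_k\leq r,\qquad d(0,\psi)\leq c_0r,
\]
then the modified flow $\psi(t)$ starting at $\psi$ is smooth for all $t\geq0$ and satisfies $\|\psi(t)\|_k\leq r$. Moreover, $\|\psi(t)\|_{C^m}\leq C(m,\tau)$ for all $m$ and all $t\geq\tau>0$.
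\end{prop}

\begin{proof}
The right side of \eqref{E-modpde} is a smooth function of the $4$-jet which vanishes at $0$. It has the form $-(1-\Delta)^2\psi+P\psi+Q(\psi)$, where $P$ is linear of order two and $Q$ vanishes to second order. By the Moser estimates \cite[Chapter 13]{Taylor}, $\|Q(\psi)\|_{k-2}\leq C\|\psi\|_{C^4}\|\psi\|_{k+2}$. Take $r_0$ small. As long as $\|\psi(t)\|_k\leq2r_0$, interpolation and \eqref{E-darvas} give
\begin{align*}
\frac12\frac d{dt}\|\psi\|_k^2&\leq-(1-Cr_0)\|\psi\|_{k+2}^2+C\|\psi\|_k\|\psi\|_{k+2}\\
&\leq-\frac12\|\psi\|_{k+2}^2+C\|\psi\|_0^2\leq-\frac12\|\psi\|_k^2+C_1d^2(0,\psi).
\end{align*}
The distance $d(0,\psi(t))$ does not increase. So if $C_1c_0^2<1/2$, the norm never exceeds $r$. In particular, the metrics stay uniformly equivalent and the potentials stay bounded in $C^{3,\alpha}$. On such a set, the Calabi flow has a uniform existence time and uniform $C^m$ bounds at positive times \cite[Section 3]{ChenHe}. This gives the remaining assertions.
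\end{proof}

The next proposition is the inductive step of the regularity argument.

\begin{prop}\label{P-half}
Let $\beta>0$ and $b=\min(\beta/2,1/(4k))$. The following holds for all $\e>0$ below a threshold depending only on $(M,\omega)$ and $\beta$. Suppose $\psi$ is smooth with $\|\psi\|_k\leq r_0$, and $u\in\cE^2$ satisfies
\[
d(\psi,u)\leq\e,\qquad B_\psi(u)\leq\e^{2-b},\qquad\|(u-\psi)_-\|_{L^n(\mu_u)}\leq\e^\beta .
\]
Then there is a smooth function $h$ with $\|h\|_k\leq\e^{1/2}$ and $d(\psi+h,u)\leq\e/2$.
\end{prop}

\begin{proof}
Let $w=u-\psi$. By \eqref{E-darvas}, \eqref{E-BH} and \eqref{E-IJ},
\[
\int_Mw^2(d\mu_0+d\mu_u)\leq C\e^2,\qquad H+\int_M|\p w|_\omega^2\,d\mu_0\leq C\e^{2-b}.
\]
Let $h$ be the $L^2(\mu_0)$ projection of $w$ onto the eigenfunctions of $-\Delta$ with eigenvalue at most $\e^{-2b}$. Then
\[
\|h\|_k\leq C\e^{1-kb}\leq\e^{1/2},\qquad\int_M(w-h)^2d\mu_0\leq C\e^{2+b}.
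\]
In particular $\|\psi+h\|_k\leq2r_0$, so $\psi+h\in\cH$ and $\mu_{\psi+h}\leq C\mu_0$.

It remains to estimate $w-h$ in $L^2(\mu_u)$. Put $\delta=\e^b$, and note that $b\leq1/(n+2)$. The function $w$ is $2\omega$-plurisubharmonic. The sub-mean value inequality on coordinate balls of radius $r=\e^{1/(n+2)}$ gives
\[
\sup w\leq C(\e r^{-n}+r^2)\leq\delta .
\]
Also $|h|\leq\delta$. Since $f\leq2+2q$, we get
\[
\int_{\{w\geq-2\delta\}}(w-h)^2d\mu_u\leq2\int_M(w-h)^2d\mu_\psi+18\delta^2H\leq C\e^{2+b}.
\]
Next, $m=\mu_u(w<-\delta)\leq C\e^{2-2b}$, so $\delta m^{-1/n}\geq c\,\e^{-1/n}$. By \eqref{E-tail},
\[
\int_{\{w<-2\delta\}}(w-h)^2d\mu_u\leq4\int_{\{w<-2\delta\}}w^2d\mu_u\leq C\e^\beta\e^{2-b}\leq C\e^{2+b}.
\]
By \eqref{E-darvas}, $d^2(\psi+h,u)\leq C\e^{2+b}\leq\e^2/4$.
\end{proof}

We can now prove the main theorem. We shall often use the fact that a nonincreasing function $F$ is differentiable almost everywhere, with $\int_s^t(-F')\leq F(s)-F(t)$.

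\begin{proof}[Proof of Theorem \ref{T-1}]
Let $D(t)=d(u(t),\cO)$ and $\pi_t=\pi(u(t))$. Points of $\cO$ are stationary, so $D$ is nonincreasing. Also $d(0,\pi_t)\leq d(0,u(0))$, so the $\pi_t$ are bounded in $C^\infty$. If $D$ vanishes at some time, the flow is stationary from then on and there is nothing to prove. We therefore assume $D>0$. Apply \eqref{E-evi} with the stationary solution $\pi_t$. For almost every $t$,
\begin{equation}\label{E-D}
D(t)D'(t)\leq-B_{\pi_t}(u(t)).
\end{equation}

\emph{Step 1: convergence in $d_1$.} For $s\geq t$, the projection inequality in CAT(0) spaces gives
\[
d^2(\pi_t,\pi_s)\leq d^2(\pi_t,u(s))-D(s)^2\leq D(t)^2-D(s)^2 .
\]
So $\pi_t$ converges to some $u_\infty\in\cO$. By \eqref{E-D} and Corollary \ref{C-poinc}, the function $d_1^2(u(t),\pi_t)$ is integrable on $[0,\infty)$. It is also uniformly continuous, because $d(u(t+s),u(t))\leq d(u(s),u(0))$. Hence it tends to zero, which proves (1).

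\medskip
Smooth convergence clearly implies \eqref{E-hyp}. We prove the converse and (2) together. If $n\leq2$, let $\kappa=0$ and $a\equiv1$. If $n\geq3$, let
\[
a(t)=\big(1+\|u(t)_-\|_{L^p(\mu_{u(t)})}\big)^\kappa\in[1,\infty].
\]
This function is lower semicontinuous, since $\mu_{u(t)}$ is weakly continuous in $t$ and $u$ is jointly upper semicontinuous by Hartogs' lemma. In both cases $\int_0^\infty a^{-1}dt=\infty$. Put $\beta=(1-\kappa)/3>0$. For $n\geq3$ we have $\frac1n=\frac{1-\kappa}2+\frac\kappa p$. So in all dimensions, H\"older's inequality and \eqref{E-darvas} give
\begin{equation}\label{E-N}
\|(u(t)-\psi)_-\|_{L^n(\mu_{u(t)})}\leq C\,d(\psi,u(t))^{3\beta}a(t)
\end{equation}
for $\psi\in\cH$, where $C$ depends on $\psi$ only through a bound for $\|\psi\|_{C^0}$.

\medskip
\emph{Step 2: convergence in $d$, and a set of good times.} Combining \eqref{E-D}, \eqref{E-N} and Corollary \ref{C-poinc}, we get almost everywhere
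\begin{equation}\label{E-ode}
D'\leq-\frac{c\,D}{1+D^{3\beta}a} .
\end{equation}
Since $D$ is bounded and $a\geq1$, this gives $(\log D)'\leq-c'/a$. Hence $D(t)\to0$. Define
\[
S=\{t>0:a(t)\leq D(t)^{-\beta}\}.
\]
Outside $S$ we have $1+D^{3\beta}a\leq CD^\beta a$, so \eqref{E-ode} gives $(D^\beta)'\leq-c''/a$. Thus $a^{-1}$ is integrable on the complement of $S$. Since $a^{-1}\leq1$, the Lebesgue measure of $S$ is
\begin{equation}\label{E-S}
|S|=\infty .
\end{equation}

\emph{Step 3: the iteration.} Let $\e_0>0$ be small, and choose $t_0>0$ with $D(t_0)\leq\e_0$. Applying an element of $\Gamma$ to the flow, we may assume $\pi_{t_0}=0$. We keep the original $a(t)$ and $S$. Since the original $\pi_t$ are uniformly bounded, \eqref{E-N} still holds for $\|\psi\|_k\leq r_0$, with a constant independent of $t_0$ and $\e_0$. We now have $d(0,u(t))\leq\e_0$ for $t\geq t_0$. Put
\[
\e_j=2^{-j}\e_0,\qquad \varrho_j=\frac{r_0}2+\sum_{i<j}\e_i^{1/2}.
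\]
We take $\e_0$ so small that $\varrho_j\leq r_0$ for all $j$, that $2\e_0\leq c_0r_0/2$, and that Proposition \ref{P-half} applies for all $\e\leq\e_0$. By \eqref{E-orbit}, we can also arrange that $\|\psi\|_k\leq r_0/2$ for all $\psi\in\cO$ with $d(0,\psi)\leq\e_0$.

We construct times $t_0\leq t_1\leq\cdots$ and smooth potentials $\psi_j$, starting with $\psi_0=0$, such that
\begin{equation}\label{E-ind}
d(\psi_j,u(t_j))\leq\e_j,\qquad\|\psi_j\|_k\leq \varrho_j,\qquad|S\cap[t_j,t_{j+1}]|\leq\e_j^b .
\end{equation}
Suppose $t_j$ and $\psi_j$ are given. Let $\psi_j(t)$, $t\geq t_j$, be the modified flow with $\psi_j(t_j)=\psi_j$. Since $d(0,\psi_j)\leq2\e_0$, Proposition \ref{P-stab} shows that it is smooth, with $\|\psi_j(t)\|_k\leq \varrho_j$. The function $F(t)=\frac12d^2(\psi_j(t),u(t))$ is nonincreasing and at most $\e_j^2/2$.

By \eqref{E-S}, there is $s_j$ with $|S\cap[t_j,s_j]|=\e_j^b$. This set must contain a time $t_{j+1}$ at which $F$ is differentiable and $-F'\leq\e_j^{2-b}$. Write $\psi=\psi_j(t_{j+1})$ and $u=u(t_{j+1})$. By \eqref{E-evi},
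\[
d(\psi,u)\leq\e_j,\qquad B_\psi(u)\leq\e_j^{2-b}.
\]
If $D(t_{j+1})\leq\e_j/2$, we take $\psi_{j+1}=\pi(u)$. Then $d(0,\psi_{j+1})\leq\e_0$, and \eqref{E-ind} holds. Otherwise $a(t_{j+1})\leq(\e_j/2)^{-\beta}$, since $t_{j+1}\in S$. For small $\e_0$, \eqref{E-N} then gives
\[
\|(u-\psi)_-\|_{L^n(\mu_u)}\leq C\e_j^{2\beta}\leq\e_j^\beta .
\]
In this case we take $\psi_{j+1}=\psi+h$, with $h$ from Proposition \ref{P-half}. This completes the induction.

\medskip
\emph{Step 4: regularity and exponential convergence.} Since $\sum_j\e_j^b<\infty$ and $|S|=\infty$, the times $t_j$ increase to a \emph{finite} limit $T$. For $t>T$ we have $d(\psi_j(t),u(t))\leq\e_j\to0$. By Proposition \ref{P-stab} and \eqref{E-modpde}, the solutions $\psi_j(t)$ satisfy $\omega_{\psi_j(t)}\geq\omega/2$, and all their derivatives are bounded on $M\times[T+\tau,\infty)$ uniformly in $j$, for each $\tau>0$. So $u(t)$ is a smooth solution for $t>T$, and it is bounded in every $C^m$ for $t\geq T+1$.

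In particular $a(t)$ is bounded for $t\geq T+1$, and \eqref{E-ode} gives $D(t)\leq Ce^{-2\lambda t}$ for some $\lambda>0$. For $s\geq t$,
\[
d(u(s),u(t))\leq d(u(s),\pi_t)+d(\pi_t,u(t))\leq2D(t).
\]
Letting $s\to\infty$ and using \eqref{E-darvas}, we get $\|u(t)-u_\infty\|_0\leq Ce^{-2\lambda t}$. The interpolation inequality $\|\cdot\|_m^2\leq\|\cdot\|_0\|\cdot\|_{2m}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-main}]
Integration in time shows that (b) implies (a). Under (a), formula \eqref{E-mod} gives $u(t)\geq-C(1+t)^{n/(n-2)}$, so \eqref{E-hyp} holds with $p=\infty$.

The exponent in (c) equals $1/\kappa-1$. The $d_p$-length of $\phi$ on $[0,t]$ is therefore at most $C(1+t)^{1/\kappa}$, while $d_p(0,T_t^\theta0)\leq Ct$. Hence $d_p(0,u(t))=d_p(T_t^\theta0,\phi(t))\leq C(1+t)^{1/\kappa}$, and \eqref{E-hyp} follows from \eqref{E-darvas}.

For (d) we use the following form of the $C^0$ estimate of Chen--Cheng \cite{ChenCheng}, proved in \cite[Section 2.3]{LW}: the oscillation of $u\in\cH$ is bounded in terms of $(M,\omega)$, an upper bound for the entropy of $\mu_u$ relative to $\mu_0$, and an upper bound for $R_u$. By \eqref{E-evi} with $\psi\equiv0$, we have $B_0(u(t))\leq1$ outside a set of times of finite measure. At all such times the entropy is uniformly bounded by \eqref{E-BH}, and hence so is the oscillation of $u(t)$. Since $d(0,u(t))$ is bounded, $\|u(t)\|_{C^0}$ is uniformly bounded at these times. This gives \eqref{E-hyp}.
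\end{proof}

\section{A weak solution which never becomes smooth}

Finite entropy implies membership in $\cE^{n/(n-1)}$, and this exponent is optimal \cite{DGL}. So the entropy controls the distance $d$ only when $n\leq2$. The following example shows that this affects the flow itself.

\begin{proof}[Proof of Theorem \ref{T-2}]
Let $P=\{x_i\geq0,\ |x|\leq1\}$ be the moment simplex of $\mathbb{CP}^n$, where $|x|=x_1+\cdots+x_n$. Let $U_*$ be the symplectic potential of $\omega_{FS}$. The Legendre transform identifies torus invariant potentials in $\cE^2$ with convex functions $U_*+W$, where $W\in L^2(P)$. It takes $d$ to a constant multiple of the $L^2(P)$ distance, and bounded potentials to bounded functions \cite{DG}. The weak flow preserves torus invariance.

Let $g\geq0$ be smooth and convex on a neighborhood of $P$. For $s>0$, the function $U_*+sg$ corresponds to a potential $v_s\in\cH$. By Donaldson's formula \cite{Donaldson02}, $K(v_s)-K(0)$ is a positive multiple of
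\[
-\int_P\log\frac{\det D^2(U_*+sg)}{\det D^2U_*}\,dx+s\int_{\p P}g\,d\sigma-sA\int_Pg\,dx ,
\]
where $A>0$ and $d\sigma$ is a constant multiple of Lebesgue measure on each facet. The first and last terms are nonpositive, so $K(v_s)\leq K(0)+Cs\int_{\p P}g\,d\sigma$.

Let $U_*+W_t$ correspond to an invariant weak flow. Apply \eqref{EVI} on $[0,t]$ with $v=v_s$, divide by $s$, and let $s\to\infty$. This gives
\begin{equation}\label{E-toric}
\int_PW_t\,g\,dx\geq\int_PW_0\,g\,dx-Ct\int_{\p P}g\,d\sigma .
\end{equation}

Now take $W_0(x)=|x|^{-1}\log(1/|x|)$. It is convex and lies in $L^p(P)$ for all $p<n$, hence in $L^2(P)$. Choose a smooth convex function $G\geq0$ on $\mathbb R$ which is positive on $[0,1)$ and vanishes on $[1,\infty)$. For small $\nu>0$, put $g(x)=G(|x|/\nu)$ in \eqref{E-toric}. We obtain
\[
C\nu^{n-1}\|W_t\|_{L^n(P)}\geq\int_PW_t\,g\,dx\geq\nu^{n-1}\big(c\log(1/\nu)-Ct\big).
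\]
Letting $\nu\to0$ shows that $W_t\notin L^n(P)$. So $\phi(t)$ is unbounded for every $t$.
\end{proof}

\begin{rmk}
In this example $\phi(t)$ converges in $d_1$ to a Fubini--Study potential, by \cite{BDL}. The example shows that a proof of \eqref{E-hyp} for smooth initial data must use more about the initial potential than its membership in $\cE^2$.
\end{rmk}

\end{document}
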